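\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\rad{\operatorname{rad}}
\def\rk{\operatorname{rk}}
\def\X{\mathcal X}
\def\C{\mathcal C}
\def\N{\mathcal N}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof}\ }
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}{\Large\bf Wildness implies Expansion}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

In this paper $k$ is an algebraically closed field of any characteristic, $\Lambda$ is a finite-dimensional $k$-algebra, and $\tau=DTr$. Modules are left modules, finite-dimensional unless otherwise stated, and maps are composed from right to left. ``Almost all'' allows finitely many exceptions up to isomorphism.

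By Drozd's theorem \cite{D}, either $\Lambda$ is tame, so that finitely many one-parameter families cover the indecomposables of each dimension, or it is wild in the following sense.

\st{Definition 1} A {\it wild bimodule of rank $r$} is a $\Lambda$-$k\langle x,y\rangle$-bimodule $T$, free of rank $r$ on the right, such that $T\otimes_{k\langle x,y\rangle}-$ preserves indecomposability and sends non-isomorphic modules to non-isomorphic modules. The algebra is {\it wild} if it has a wild bimodule.

\st{Definition 2} An indecomposable module $M$ is {\it homogeneous} if $\tau M\cong M$, and {\it expanding} if $\dim\tau M>\dim M$.

The {\it number of parameters} of a $GL_d$-stable constructible set $\X$ of $d$-dimensional modules is $\max_s(\dim\X_s-s)$, where $\X_s$ is the union of the orbits of dimension $s$ in $\X$. Let $p(d)$ be the largest such number in dimensions at most $d$. Let $h(d)$ be the number of parameters of the homogeneous indecomposables of dimension $d$, or $0$ if there are none.

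\medskip

Crawley-Boevey \cite{CB1} proved that over a tame algebra almost all indecomposables of each dimension are homogeneous and lie in homogeneous tubes, and he conjectured the converse. For bocses the converse is false \cite{BCLZ}. For algebras it is the main theorem of Zhang and Xu \cite{ZX1,ZX2}, who use reductions of matrix bimodule problems. Recently Chen, Chen, Wen and Xia \cite{CCWX} gave a shorter proof together with a bound: a wild bimodule of rank $r$ forces infinitely many non-homogeneous indecomposables in some dimension $d\leqslant r^2$.

We obtain the optimal bound, with expanding modules in place of non-homogeneous ones. We also show that the expanding modules already form a wild class, and that the homogeneous ones depend on strictly fewer parameters asymptotically.

\st{Main Theorem 3} Suppose that $\Lambda$ has a wild bimodule of rank $r$.

(i) For some $d\leqslant r$ there are infinitely many non-isomorphic expanding indecomposables of dimension $d$.

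(ii) There are a wild bimodule $T'$ and a rational number $\rho>1+\frac1{r+1}$ such that
$$\dim\tau(T'\otimes V)=\rho\,\dim(T'\otimes V)\quad\mbox{for every $k\langle x,y\rangle$-module $V$}.$$

(iii) The number $c=\limsup p(d)/d^2$ satisfies $1/r^2\leqslant c<\infty$, and
$$\limsup_{d\to\infty}\frac{h(d)}{d^2}\leqslant\frac{c}{1+c}<c.$$

Consequently an algebra is tame if and only if $\dim\tau M\leqslant\dim M$ for almost all indecomposables $M$ of each dimension.

\medskip

The bound in (i) is attained for every $r\geqslant2$. Take an algebra Morita equivalent to the $3$-Kronecker algebra whose simple modules have dimensions $1$ and $r-1$. It has a wild bimodule of rank $r$, and its indecomposables of dimension less than $r$ are simple. We do not claim that the constants in (ii) and (iii) are optimal.

Our second theorem extends Crawley-Boevey's description of the components to all algebras. A component of the Auslander-Reiten quiver is {\it quasi-serial} if it is $\mathbb ZA_\infty$ or a stable tube.

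\st{Theorem 4} Let $\Lambda$ be of any representation type.

(i) All but countably many components are quasi-serial.

(ii) For almost all indecomposables $M$ of each dimension, the almost split sequence ending in $M$ has at most two indecomposable middle terms.

(iii) Let $k$ be uncountable. If $\Lambda$ is tame, all but countably many components are homogeneous tubes. If $\Lambda$ is wild, $|k|$ components are $\mathbb ZA_\infty$ or stable tubes of rank at least $2$.

\medskip

Part (i) is empty for countable $k$, but its source, Theorem 2.3.1, applies to every $k$. Quasi-seriality is known for special classes, such as the regular components of wild hereditary algebras \cite{R} and the stable components of wild blocks of group algebras \cite{E}. Both shapes in (iii) are needed. Wild hereditary algebras have no tubes, whereas the preprojective algebra of type $A_6$ is wild and has $\tau^6M\cong M$ for all non-projective indecomposables \cite{GLS}.

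Section 1 builds on \cite{CCWX}. The use of self-extensions coming from derivations, their naturality, the induction through images and the inequality (1.3-1) are taken from that paper. The new points there are Proposition 1.2.1 and the choice of the submodule in Proposition 1.3.2. Section 2 combines the theory of endofinite modules \cite{CB2,Kr} with additive functions in the manner of \cite{HPR}; its key is the factorization in Lemma 2.2.1. The construction in Section 3 is modelled on the configuration MW2 of \cite{ZX1} and on the wild submodule categories of \cite{RS}.

\section{Self-extensions given by Derivations}

This section contains the arguments for parts (i) and (iii) of the main theorem.

\subsection{Extensions of the base field}

For a field $L\supseteq k$, write $\Lambda_L=L\otimes_k\Lambda$ and $X_L=L\otimes_kX$. Dimensions of $\Lambda_L$-modules are taken over $L$. The functors $\Hom$, $\Ext^1$ and $\tau$ commute with field extensions.

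An indecomposable $\Lambda$-module $X$ has $\End X/\rad=k$. Hence $X_L$ is indecomposable, and almost split sequences remain almost split over $L$ (see \cite{Ka}). The indecomposable projective and injective $\Lambda_L$-modules are defined over $k$. So each component of the Auslander-Reiten quiver of $\Lambda$ is also a component for $\Lambda_L$.

We call a $\Lambda_L$-module $M$ {\it moving} if it has no non-zero direct summand of the form $X_L$. For indecomposable $X$, the module $X_L$ is a summand of $M$ exactly when the pairing
$$\Hom(M,X_L)\times\Hom(X_L,M)\to\End(X_L)/\rad=L$$
is non-zero. Thus being moving is unaffected by enlarging $L$. If $M$ is moving, so is $\tau M$.

A first-order condition with coefficients in $k$ defines a constructible set, and a first-order statement has the same truth value over $k$ and over every algebraically closed extension. We refer to this as {\it transfer}. In bounded dimension it applies to isomorphism, indecomposability, homogeneity, the value of $\dim\tau M$, and the number of middle terms of an almost split sequence. In particular, a wild bimodule stays wild over every algebraically closed extension.

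A {\it function field} will mean a finitely generated extension of $k$ of transcendence degree one.

\st{Lemma 1.1.1} Let $\X$ be a stable constructible set of indecomposables having infinitely many orbits. Then $\X$ has $|k|$ orbits, and it has a moving point over a function field.

\pf Some irreducible locally closed subset of some $\X_s$ meets two orbits, so it contains an irreducible curve meeting both. Orbits are closed in $\X_s$, so each meets this curve in a finite set. Take the generic point of the curve.\eop

\subsection{Split or almost split}

Let $\partial$ be a $k$-derivation of $L$ and $M$ a $\Lambda_L$-module. Let $M_\partial$ be the $\Lambda$-module $M\oplus M$, on which $\lambda\in L$ acts by $\lambda(u,v)=(\lambda u+\partial(\lambda)v,\lambda v)$. We get an exact sequence of $\Lambda_L$-modules
$$\xi_\partial(M):\quad 0\to M\to M_\partial\to M\to0.$$
It is functorial in $M$. Therefore every $f:M\to N$ satisfies
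$$f_*\xi_\partial(M)=f^*\xi_\partial(N)\quad\mbox{in }\Ext^1(M,N).\eqno(1.2\mbox{-}1)$$
If $M$ is given by matrices $R:\Lambda\to M_d(L)$, then $\xi_\partial(M)$ is, up to sign, the class of the cocycle $\partial R$. So it is $L$-linear in $\partial$, and it vanishes for $M=X_L$. The construction makes sense for any $k$-algebra and commutes with $T\otimes-$.

\st{Proposition 1.2.1} Suppose that $\Lambda$ has only finitely many expanding indecomposables of dimension at most $d$. Then, for every indecomposable $\Lambda_L$-module $M$ of dimension at most $d$, the sequence $\xi_\partial(M)$ is split or almost split.

\pf We use induction on $\dim M$, and may assume $\xi_\partial(M)\ne0$. Then $M$ is moving. It is not expanding: otherwise $M_{\bar L}$ would have an expanding indecomposable summand, which by transfer would be defined over $k$.

The non-split epimorphism $M_\partial\to M$ factors through the right almost split map to $M$. This gives $w:M\to\tau M$ such that $w_*\xi_\partial(M)$ is almost split. If $w$ is injective, it is an isomorphism because $\dim\tau M\leqslant\dim M$, and we are done.

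Otherwise write the image of $w$ as a sum of indecomposables $W_i$, and let $a_i:M\to W_i$ be the induced maps. Since $\dim W_i<\dim M$, the sequence $\xi_\partial(W_i)$ is split or almost split, and $a_i$ is not a split epimorphism. Hence
$$(a_i)_*\xi_\partial(M)=a_i^*\xi_\partial(W_i)=0\quad\mbox{for all }i.$$
So $w_*\xi_\partial(M)=0$, a contradiction.\eop

\st{Corollary 1.2.2} If $\Lambda$ has a wild bimodule $T$ of rank $r$, then it has infinitely many expanding indecomposables in some dimension $d\leqslant r$.

\pf Let $L=k(s,t)$, and let $V=L$ with $x,y$ acting as $s,t$. Put $\partial=\partial/\partial s$ and $\partial'=\partial/\partial t$. On $V_\partial$ the element $x$ acts as a Jordan block of size $2$ and $y$ as a scalar. On $V_{\partial'}$ the roles are reversed.

By transfer, $M=T\otimes V$ is indecomposable of dimension $r$, and $M_\partial=T\otimes V_\partial$ and $M_{\partial'}=T\otimes V_{\partial'}$ are non-isomorphic indecomposables. So $\xi_\partial(M)$ and $\xi_{\partial'}(M)$ are non-split, and they cannot both be almost split. Apply Proposition 1.2.1 with $d=r$.\eop

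\subsection{The number of parameters}

Let $\rk M$ be the dimension of the $L$-space of all classes $\xi_\partial(M)$.

\st{Lemma 1.3.1} (i) $\rk M\leqslant p(\dim M)$.

(ii) A stable constructible set with $n$ parameters has a point $M$ over some field with $\rk M\geqslant n$.

\pf Put $d=\dim M$. The coboundaries of $M$ form a space of dimension $d^2-\dim\End M$, which is the dimension of the orbit of $M$.

(i) Let $Y$ be the smallest closed subvariety over $k$ containing the point $M$, and let $Z$ be the closure of $GL_d\cdot Y$. The smooth points of $Z$ whose orbit has the maximal dimension $s$ form a non-empty stable open set. It meets $Y$, so it contains $M$. The tangent space of $Z$ at $M$ therefore has dimension $\dim Z$. It contains the coboundaries and all cocycles $\partial R$. Hence $\rk M\leqslant\dim Z-s\leqslant p(d)$.

(ii) Choose an irreducible locally closed $Z\subseteq\X_s$ of dimension $n+s$, and let $M$ be its generic point. The derivations of $k(Z)$ form a space of dimension $n+s$, on which $\partial\mapsto\partial R$ is injective.\eop

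\st{Proposition 1.3.2} If $0<c<\infty$, then $\limsup h(d)/d^2\leqslant c/(1+c)$.

\pf By Lemma 1.3.1 (ii) and the Noether-Deuring theorem, it suffices to bound $\rk M$ for an indecomposable $\Lambda_L$-module $M$ of dimension $d$ with an isomorphism $\theta:M\to\tau M$. Put $E=\End M$ and $J=\rad E$.

The Auslander-Reiten formula embeds $\Ext^1(M,M)$ in the dual of $E$, sending $\zeta$ to
$$f\mapsto\langle\zeta,\theta f\rangle=\langle f_*\zeta,\theta\rangle.$$
Let $W\subseteq M$ be a submodule. If $\xi_\partial(W)=0$, then by (1.2-1) the functional of $\xi_\partial(M)$ vanishes on $\Hom(M,W)\subseteq E$. Thus
$$\rk M\leqslant\rk W+\dim E/\Hom(M,W).\eqno(1.3\mbox{-}1)$$

Put $m_0=cd/(1+c)$. In a composition series of $M$ as a $\Lambda_L\otimes_LE$-module, choose consecutive terms $W\subset W'$ with
$$\dim M/W'<m_0\leqslant m:=\dim M/W.$$
Since $JW'\subseteq W$, each $f\in J$ induces a linear map $M/W'\to M/W$. This map is zero exactly when $f\in\Hom(M,W)$. Also $\dim E/J\leqslant d$. So (1.3-1) and Lemma 1.3.1 (i) give
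$$\rk M\leqslant p(d-m)+m_0m+d\leqslant c(d-m)^2+m_0m+o(d^2),$$
uniformly in $m$. The function $c(d-m)^2+m_0m$ is convex in $m$, and it takes the value $cd^2/(1+c)$ at both ends of $[m_0,d]$.\eop

\section{Modules over Function Fields}

Here we regard modules over a function field $K$ as infinite-dimensional $\Lambda$-modules, and use this to determine their Auslander-Reiten components.

\subsection{Generic summands}

A $\Lambda$-module $A$ of arbitrary dimension is {\it endofinite} if its length $\ell(A)$ over $\End_\Lambda A$ is finite. We use the following published facts.

(F1) \cite[\S4]{CB2} An endofinite module is pure-injective. It is a direct sum of indecomposable endofinite modules belonging to finitely many isomorphism classes. Each of these has a local endomorphism ring with nilpotent radical.

(F2) \cite{Kr} For any module $M$ with minimal projective presentation $P_1\to P_0$, let $\tau M$ be the kernel of $D\Lambda\otimes_\Lambda P_1\to D\Lambda\otimes_\Lambda P_0$. Then $\tau$ induces an equivalence from all modules modulo projectives to all modules modulo injectives.

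A $\Lambda_L$-module is endofinite over $\Lambda$. Its minimal projective presentation is also one over $\Lambda$, so the two meanings of $\tau$ agree.

For an indecomposable endofinite $A$, put
$$D_A=\End_\Lambda A/\rad,\qquad H_A(M)=\Hom_\Lambda(A,M)/\rad(A,M).$$
If $M$ is a $\Lambda_K$-module, then $H_A(M)$ is a $K$-$D_A$-bimodule. Put $\chi_A(M)=\dim_KH_A(M)$.

\st{Lemma 2.1.1} Let $M$ be a moving $\Lambda_K$-module.

(i) Over $\Lambda$, it is a finite direct sum of infinite-dimensional indecomposables $A$, and each $D_A$ is a function field.

(ii) $\End_\Lambda M/\rad$ is finite-dimensional over $K$, and $\dim M=\sum_A\chi_A(M)\ell(A)$.

(iii) The map $A\mapsto\tau A$ is a bijection between the isomorphism classes of indecomposable $\Lambda$-summands of $M$ and of $\tau M$. Moreover $D_{\tau A}\cong D_A$ and $\chi_{\tau A}(\tau M)=\chi_A(M)$.

\pf Suppose first that a finite-dimensional indecomposable $X$ is a $\Lambda$-summand of $M$. Adjunction gives $\Lambda_K$-maps
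$$X_K\to M\to\Hom_k(K,X)=K^*\otimes_kX,\qquad K^*=\Hom_k(K,k).$$
Their composite is an element of $K^*\otimes\End X$ whose value at $1\in K$ is $1_X$. Following it by a suitable $K$-linear form $K^*\to K$ gives an automorphism of $X_K$. This is impossible, since $M$ is moving.

Now let $e\in E=\End_\Lambda M$ be a projection onto an indecomposable summand $A$. Then $H_A(M)$ is the simple top of $Ee$. Since $eM=A$, it occurs exactly $\ell(A)$ times in a composition series of ${}_EM$. So $\chi_A(M)$ is finite, and $D_A^{\rm op}$ embeds in a matrix ring over $K$.

By Kaplansky's theorem on rings with a polynomial identity, $D_A$ is finite over its centre. The centre embeds in a finite extension of $K$, so it is $k$ or a function field. By Tsen's theorem $D_A$ is commutative. It is not $k$, because $A$ is infinite-dimensional.

The composition factors of $H_A(M)$ over $K\otimes_kD_A$ are finite field extensions of $K$, hence are also finite over $D_A$. So $H_A(M)$ is finite-dimensional over $D_A$, and $A$ has finite multiplicity in $M$. Thus $E/\rad E=\prod_A\End_{D_A}H_A(M)$, and (i) and (ii) follow.

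Finally, by (i), maps between $\Lambda$-summands of moving modules that factor through a projective or an injective module lie in the radical. So (iii) follows from (F2).\eop

\st{Lemma 2.1.2} For any field $L\supseteq k$, the almost split sequence ending in a moving indecomposable $\Lambda_L$-module $M$ splits over $\Lambda$.

\pf Let $X$ be a finite-dimensional $\Lambda$-module. A $\Lambda$-map $X\to M$ extends to $X_L\to M$, which is not a split epimorphism and so lifts to the middle term. The sequence is therefore pure exact over $\Lambda$, and $\tau M$ is pure-injective by (F1).\eop

\subsection{Irreducible maps}

Fix $z\in K$ such that $K/k(z)$ is finite separable. By Hensel's lemma there is a unique $k$-algebra map
$$K\to K[[t]],\qquad\lambda\mapsto\lambda^\sharp,\qquad\mbox{with }\ z^\sharp=z+t\ \mbox{ and }\ \lambda^\sharp\equiv\lambda\pmod t.$$
If $P$ is a $\Lambda_K$-module with a nilpotent endomorphism $t$, we obtain a new $\Lambda_K$-module $P^\sharp$ of the same dimension by letting $\lambda$ act as $\lambda^\sharp$.

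\st{Lemma 2.2.1} An irreducible map $g:N\to M$ between moving $\Lambda_K$-modules is, over $\Lambda$, a split monomorphism or a split epimorphism.

\pf For a $\Lambda$-map $f$ between $\Lambda_K$-modules, put $\delta f=zf-fz$. The operator $\delta$ acts $K$-linearly on the finite-dimensional spaces $\End_\Lambda N/\rad$ and $\End_\Lambda M/\rad$. So there is $m\geqslant2$ with the following property: if a $\Lambda$-endomorphism $f$ of $N$ or $M$ is killed by some power of $\delta$, then $\delta^{m-1}f$ lies in the radical.

Let $P$ be the quotient of the $\Lambda_K[t]$-module $N[t]\oplus M[t]$ by the relations
$$t^mv=-t\,g(v)\quad(v\in N),\qquad t^mu=0\quad(u\in M).$$
As a $\Lambda_K$-module, $P=\bigoplus_{j<m}(t^jN\oplus t^jM)$, and $t$ acts nilpotently. Let $\iota_N,\iota_M$ be the inclusions of the summands with $j=0$. Let $\pi_N,\pi_M$ be the projections onto the summands with $j=m-1$. Put
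$$i=t^{m-1}\iota_N+\iota_Mg:N\to P,\qquad q=\pi_Mt^{m-1}+g\pi_N:P\to M.$$
Evaluation on the summands shows that $q$ is the projection onto $t^0M$. We have $ti=0$, $qt=0$ and $qi=g$. Hence $N\to P^\sharp\to M$ is a factorization of $g$ by $\Lambda_K$-maps. So $i$ has a retraction $f:P^\sharp\to N$, or $q$ has a section $s:M\to P^\sharp$.

In the first case $zf=f(z+t)$, so $\delta^j(f\iota_N)=ft^j\iota_N$ for all $j$. Thus $ft^{m-1}\iota_N$ is radical, and $f\iota_Mg=1-ft^{m-1}\iota_N$ is invertible.

In the second case $(z+t)s=sz$, so $\delta^j(\pi_Ms)=(-1)^j\pi_Mt^js$ for all $j$. Thus $g\pi_Ns=1-\pi_Mt^{m-1}s$ is invertible.\eop

\subsection{The shape of the components}

\st{Theorem 2.3.1} Let $L$ be algebraically closed of transcendence degree one over $k$. A component $\C$ for $\Lambda_L$ that contains a moving module is quasi-serial.

\pf By \S1.1 all modules in $\C$ are moving, so none is projective or injective.

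Any finite diagram of $\Lambda_L$-modules is defined over a function field $K\subset L$. For a finite extension $K'/K$ we have $H_A(K'\otimes_KM)=K'\otimes_KH_A(M)$. So $\chi_A(M)$ is well defined for $M\in\C$. Put $\sigma(M)=\sum_A\chi_A(M)>0$, and let $E(M)$ be the middle term of the almost split sequence ending in $M$. A $K$-form of that sequence is a direct summand of it over $\Lambda$. Lemmas 2.1.1 and 2.1.2 therefore give
$$\chi_A(E(M))=\chi_A(M)+\chi_A(\tau M),\quad\sigma(\tau M)=\sigma(M),\quad\sigma(E(M))=2\sigma(M).\eqno(2.3\mbox{-}1)$$

Let $N\to M$ be an irreducible map in $\C$. Its $K$-form is irreducible, since the splitting of a map descends from $L$ to $K$. By Lemma 2.2.1, either $\chi_A(N)\leqslant\chi_A(M)$ for all $A$, or the reverse inequality holds for all $A$. As $\dim N\ne\dim M$, we also have $\sigma(N)\ne\sigma(M)$.

\smallskip
{\it Step 1. Each $E(M)$ has an indecomposable summand $M^+$ with $\sigma(M^+)>\sigma(M)$.}

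Suppose this fails for $M$, and let $\mathcal S$ be the finite set of $A$ with $\chi_A(M)\ne0$. All summands of $E(M)$ are then supported on $\mathcal S$, hence so is $\tau M$. Thus $\tau\mathcal S=\mathcal S$, and by (2.3-1) every module in $\C$ is supported on $\mathcal S$.

Given another $\tau$-orbit in $\C$, choose a shortest path $M_s\to\cdots\to M_1\to M_0=M$ starting in it. The $M_j$ lie in distinct orbits, so $M_{j+1}\oplus\tau M_{j-1}$ is a summand of $E(M_j)$. Hence
$$\sigma(M_{j+1})+\sigma(M_{j-1})\leqslant2\sigma(M_j).$$
Since $\sigma(M_1)<\sigma(M_0)$, we get $\sigma(M_s)<\sigma(M)$. So $\sigma$ is bounded on $\C$, and by Lemma 2.1.1 (ii) so is the dimension.

By Auslander's theorem \cite[VI.1.4]{ARS}, a component of bounded dimension consists of all the indecomposables of a block. It therefore contains a projective module, a contradiction.

\smallskip
{\it Step 2.} Write $E(M)=M^+\oplus M^-$, so that $\sigma(M^-)<\sigma(M)$. If $N$ is an indecomposable summand of $E(M)$, then $\tau M$ is a summand of $E(N)$, so $\sigma(N)\geqslant\sigma(M)/2$. Hence $M^-$ is zero or indecomposable. The modules $M^\pm$ are thus uniquely determined, and their formation commutes with $\tau$. Comparing values of $\sigma$, we find
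$$(M^+)^-=\tau M,\qquad (M^-)^+=\tau M\quad\mbox{if }M^-\ne0.$$

Choose $M_1\in\C$ with $\sigma(M_1)$ minimal, so that $M_1^-=0$. Put $M_0=0$ and $M_{j+1}=M_j^+$. The almost split sequences are
$$0\to\tau M_j\to M_{j+1}\oplus\tau M_{j-1}\to M_j\to0.$$
So the modules $\tau^nM_j$ exhaust $\C$, and $\sigma(M_j)=j\sigma(M_1)$. Moreover $\tau^nM_j\cong M_j$ if and only if $\tau^nM_1\cong M_1$. Hence $\C$ is $\mathbb ZA_\infty$ or a stable tube.\eop

\section{Wild Families of Expanding Modules}

We now turn one family of expanding modules into a wild bimodule. The bimodule is constructed over a function field, and a finite criterion carries it down to $k$.

\subsection{Triangular bimodules}

Let $\Sigma$ be the path algebra of the five subspace quiver, with arrows $\alpha_i:i\to\infty$ for $0\leqslant i\leqslant4$. We write $V_i=e_iV$ for a $\Sigma$-module $V$.

Consider a $\Lambda_L$-$\Sigma_L$-bimodule $U$ with a chain $0=U_0\subset\cdots\subset U_s=U$ of right submodules and isomorphisms $U_j/U_{j-1}\cong e_{i(j)}\Sigma_L$. Assume that every vertex occurs among the $i(j)$. The functors $F=U\otimes_{\Sigma_L}-$, $F_j=U_j\otimes_{\Sigma_L}-$ and $F/F_j$ are exact, and $F_jV/F_{j-1}V=V_{i(j)}$.

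\st{Definition 3.1.1} A $\Lambda_L$-map $\varphi:FV\to FV'$ is {\it triangular} if it preserves the chain and there is a $\Sigma_L$-map $\bar\varphi:V\to V'$ such that $\varphi$ induces $\bar\varphi_{i(j)}$ on the $j$-th factor for every $j$. We call $U$ {\it triangular} if all $\Lambda_L$-maps $F(\Sigma_L)\to F(D\Sigma_L)$ are triangular.

\st{Lemma 3.1.2} If $U$ is triangular, then $F$ preserves indecomposability and non-isomorphism.

\pf Let $\varphi:FV\to FV'$. For all $f:\Sigma_L\to V$ and $f':V'\to D\Sigma_L$, the map $F(f')\varphi F(f)$ is triangular. The maps $f$ are jointly surjective and the maps $f'$ are jointly injective. By exactness, $\varphi$ preserves the chain. The maps it induces on the factors agree at equal vertices and commute with the arrows, since this holds after composing with all $f$ and $f'$. So $\varphi$ is triangular.

The assignment $\varphi\mapsto\bar\varphi$ respects composition and identities, and an endomorphism with $\bar\varphi=0$ is nilpotent. Both assertions follow.\eop

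To control the translate, let $I_S$ denote the injective hull of a simple $\Lambda$-module $S$, and put
$$Z=\Lambda\oplus\bigoplus_S(I_S/S)^{\dim I_S},\qquad Z'=\bigoplus_SI_S^{\dim I_S}.$$

\st{Lemma 3.1.3} For every $\Lambda_L$-module $M$,
$$\dim\tau M=\dim\Hom(M,Z_L)-\dim\Hom(M,Z'_L).$$
Hence $\dim\tau$ is additive on exact sequences that split over $\Lambda$. If $\Hom_{\Lambda_L}(U,Z_L)$ is an injective $\Sigma_L$-module, then $V\mapsto\dim\tau FV$ is additive on all exact sequences.

\pf With $\nu=D\Hom(-,\Lambda_L)$, a minimal presentation gives an exact sequence
$$0\to\tau M\to\nu P_1\to\nu P_0\to\nu M\to0.$$
The multiplicities of $(I_S)_L$ in $\nu P_1$ and $\nu P_0$ are $\dim\Ext^1(M,S_L)$ and $\dim\Hom(M,S_L)$. Their difference is $\dim\Hom(M,(I_S/S)_L)-\dim\Hom(M,(I_S)_L)$. This proves the formula.

The module $Z'_L$ is injective. The module $Z_L$ is a summand of $\Hom_k(L,Z)$, so $\Hom_{\Lambda_L}(-,Z_L)$ is exact on sequences that split over $\Lambda$. The last assertion follows by adjunction.\eop

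\subsection{A construction over a function field}

For a function field $K$, the ring $K^e=K\otimes_kK$ is a localization of the coordinate ring of a smooth irreducible affine curve over $K$. It is therefore a Dedekind domain. Let $I$ be the kernel of the multiplication $K^e\to K$. The Hochschild cohomology of a $K^e$-module $\N$ satisfies
$$H^1(K,\N)\cong I^{-1}\otimes_{K^e}\N/I\N,\qquad H^2(K,\N)=0.\eqno(3.2\mbox{-}1)$$

\st{Lemma 3.2.1} Suppose that there are infinitely many expanding indecomposables of dimension $d$. Then there are a function field $K$ and moving $\Lambda_K$-modules $A$ and $B=\tau A$ such that
$$\End_\Lambda A=K\oplus J_A,\qquad\End_\Lambda B=K\oplus J_B,\qquad\dim B\geqslant(1+1/d)\dim A,$$
where $J_A$ and $J_B$ are nilpotent ideals.

\pf Lemma 1.1.1 gives a moving module $G$ over some function field with $\dim\tau G\geqslant(1+1/d)\dim G$. By Lemma 2.1.1 (ii) and (iii), it has an indecomposable $\Lambda$-summand $A$ with $\ell(\tau A)\geqslant(1+1/d)\ell(A)$.

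Put $K=D_A$. Since $H^2(K,-)=0$ and the radical is nilpotent, the map $\End_\Lambda A\to K$ has a $k$-algebra section. This makes $A$ a $\Lambda_K$-module of dimension $\ell(A)$. It is moving, being indecomposable over $\Lambda$. By (F2), the induced map $K\to D_{\tau A}$ is an isomorphism as well, so $\dim B=\ell(\tau A)$.\eop

\st{Proposition 3.2.2} Let $K,A,B$ be as above, let $n\geqslant5$, and put $n_i=n+2i$ for $0\leqslant i\leqslant4$. There is a triangular $\Lambda_K$-$\Sigma_K$-bimodule $U$ such that $\Hom_{\Lambda_K}(U,Z_K)$ is injective and, for the simple $\Sigma_K$-modules $S_i$,
$$\begin{array}{ll}\dim FS_i=n_i\dim A,&\dim\tau FS_i=n_i\dim B\quad(0\leqslant i\leqslant4),\\
\dim FS_\infty=5\dim B,&\dim\tau FS_\infty=5\dim\tau B.\end{array}$$

\pf {\it Step 1. A map from $A$ to $B$.} Put $\N=\Hom_\Lambda(A,B)$. By Lemma 2.1.2, the almost split sequence ending in $A$ splits over $\Lambda$. It does not split over $\Lambda_K$, so it is given by a non-inner derivation $K\to\N$. By (3.2-1), $\N\ne I\N$.

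The $K^e$-submodules $\N_j=\sum_{u+v=j}J_B^u\,\N\,J_A^v$ vanish for large $j$. Let $j$ be maximal with $\N_j\not\subseteq I\N$, and put $\N'=\N_j$. Choose $w\in\N'\setminus I\N$ and a $K^e$-linear map $\mu:\N\to K$ with $\mu(w)=1$. Then
$$\mu(\N'J_A)=0=\mu(J_B\N').\eqno(3.2\mbox{-}2)$$
Take $z$ and $\sharp$ as in \S2.2. The element $z\otimes1-1\otimes z$ generates $I/I^2$, so there is $\gamma\in I^{-1}$ with $\gamma(z\otimes1-1\otimes z)\in1+I$.

\smallskip
{\it Step 2. The functor.} For a $\Sigma$-module $V$ over $k$, define $k[t]$-modules
$$X=\bigoplus_{i=0}^4k[t]/(t^{n_i})\otimes V_i,\qquad Y=k[t]/(t^5)\otimes V_\infty.$$
Define a linear map $a:X\to Y$ by $a(t^{n_i-1}v)=t^i\alpha_iv$ and $a(t^jv)=0$ for $j<n_i-1$, where $v\in V_i$.

The $\Lambda_K$-modules $(A\otimes_kX)^\sharp$ and $(B\otimes_kY)^\sharp$ make the space $\N\otimes_k\Hom_k(X,Y)$ of $\Lambda$-maps between them a $K^e$-module. The formula
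$$\theta(\lambda)=\gamma(\lambda\otimes1-1\otimes\lambda)\cdot(w\otimes a)$$
defines a derivation of $K$ with values in the submodule $\N'\otimes\Hom_k(X,Y)$. Let $FV$ be the $\Lambda$-module $(A\otimes X)\oplus(B\otimes Y)$, on which $\lambda\in K$ acts by
$$\begin{pmatrix}\lambda^\sharp&0\\ \theta(\lambda)&\lambda^\sharp\end{pmatrix}.$$
This is an exact $k$-linear functor from $\Sigma$-modules to $\Lambda_K$-modules. Hence $FV=U\otimes_{\Sigma_K}V_K$, where $U=F\Sigma$.

The functor $F$ sends exact sequences to sequences that split over $\Lambda$. So $\Hom_{\Lambda_K}(F-,Z_K)$ is exact, as in Lemma 3.1.3. Applying it to the projective resolutions of the simple $\Sigma$-modules shows that $\Hom_{\Lambda_K}(U,Z_K)$ is injective.

The module $FS_i$ has a filtration, split over $\Lambda$, with $n_i$ factors $A$. The module $FS_\infty$ has one with five factors $B$. Lemma 3.1.3 now gives the stated dimensions.

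\smallskip
{\it Step 3. The chain.} Let $\varphi:FV\to FV'$ be a $\Lambda_K$-map, with $V,V'$ defined over $k$. Write it as a matrix $(\varphi_{uv})$ of $\Lambda$-maps. Reducing $\varphi_{11}$ modulo $J_A$ and $\varphi_{22}$ modulo $J_B$ gives $K$-linear maps
$$\varphi_X:X_K\to X'_K,\qquad\varphi_Y:Y_K\to Y'_K.$$
The $\Lambda$-modules $A$ and $B$ are not isomorphic, as $\ell(A)\ne\ell(B)$. So $\End_\Lambda(A\oplus B)/\rad=K\times K$. Since $\varphi$ commutes with the action of $z$, the maps $\varphi_X,\varphi_Y$ commute with $z+t$, hence with $t$.

Choose a composition series $(A_l\oplus B_l)_l$ of $A\oplus B$ over its $\Lambda$-endomorphism ring. All $\Lambda$-maps preserve the subspaces $(A_l\otimes X)\oplus(B_l\otimes Y)$ of $FV$; in particular so do $\varphi$ and the action of $K$. Each factor is $X_K$ or $Y_K$. On it, $\varphi$ acts as $\varphi_X$ or $\varphi_Y$, and $\lambda$ acts as $\lambda^\sharp$.

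Refine these factors by the subspaces
$$t^{j+1}X_K+t^j(V_0\oplus\cdots\oplus V_i)_K\qquad\mbox{and}\qquad t^jY_K.$$
They are preserved by all $K[t]$-maps, because $n_0<\cdots<n_4$. We obtain a chain of exact subfunctors of $F$ whose factors are the $(V_i)_K$ with their usual $K$-structure. Evaluation at $\Sigma$ gives a chain in $U$ as in \S3.1.

The map $\varphi$ preserves this chain. On every factor $(V_i)_K$ it induces the same map $\bar\varphi_i$, namely the constant term of the $i$-th diagonal block of $\varphi_X$, or that of $\varphi_Y$ when $i=\infty$.

\smallskip
{\it Step 4. The maps $\bar\varphi_i$ commute with the arrows.} The $(2,1)$-entry of the equation $z\varphi=\varphi z$ is
$$\theta'(z)\varphi_{11}-\varphi_{22}\theta(z)=\varphi_{21}z^\sharp-z^\sharp\varphi_{21}.$$
Apply $\mu\otimes1$. The right side becomes a commutator with $t$. On $\Hom_K(X_K,Y_K)$, with $K$ acting on both sides through $\sharp$, multiplication by any element of $I$ has image in $[t,\Hom_K(X_K,Y_K)]$. So $(\mu\otimes1)\theta(z)$ equals $a$ plus a commutator with $t$, and similarly for $\theta'(z)$. Using (3.2-2), we obtain a $K$-linear map $b:X_K\to Y'_K$ with
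$$a'\varphi_X-\varphi_Ya=tb-bt.$$

Let $t$ now act on $X_K\oplus Y_K$ by $\left(\begin{smallmatrix}t&0\\a&t\end{smallmatrix}\right)$, and likewise for $V'$. The last equation says that $\psi=\left(\begin{smallmatrix}\varphi_X&0\\-b&\varphi_Y\end{smallmatrix}\right)$ is $K[t]$-linear. For $v\in V_i$ we have $t^{n_i}v=t^i\alpha_iv$.

Write $\varphi_X(v)=\sum t^jv_{lj}$ with $v_{lj}\in(V'_l)_K$. Only terms with $j+n_i\geqslant n_l$ occur. As $t^{n_i}$ kills $Y'_K$,
$$\varphi_Y(t^i\alpha_iv)=t^{n_i}\psi(v)=\sum_{l,j}t^{\,j+2i-l}\alpha'_lv_{lj}.$$
For $l<i$ the exponent exceeds $i$. For $l>i$ we have $j\geqslant2(l-i)$, so the exponent is at least $l>i$. Comparing the coefficients of $t^i$ gives $\bar\varphi_\infty\alpha_iv=\alpha'_i\bar\varphi_iv$.

Thus $\varphi$ is triangular. Taking $V=\Sigma$ and $V'=D\Sigma$ shows that $U$ is triangular.\eop

\subsection{The proofs of the theorems}

\st{Proof of Main Theorem 3} Part (i) is Corollary 1.2.2.

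(ii) Apply Lemma 3.2.1 with the dimension $d\leqslant r$ given by (i), and then Proposition 3.2.2. The properties of $U$ listed there are conditions of linear algebra on finitely many matrices. They persist over $\bar K$, and the existence of a bimodule with these properties is a first-order statement. By transfer there is a triangular $\Lambda$-$\Sigma$-bimodule over $k$ with the same properties and the same numerical data. Let $F$ be its functor.

Consider the classical full exact embedding $G$ of $k\langle x,y\rangle$-modules into $\Sigma$-modules. It has $(GV)_i=V$ for $i\leqslant4$ and $(GV)_\infty=V\oplus V$, with arrows
$$\binom10,\quad\binom01,\quad\binom11,\quad\binom1x,\quad\binom1y.$$
Then $FG=T'\otimes-$ for a bimodule $T'$. It is free of finite rank on the right, since it has a finite filtration with free factors. By Lemma 3.1.2, $T'$ is wild. By Lemma 3.1.3, $\dim\tau FGV=\rho\dim FGV$ for all $V$, where
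$$\rho=\frac{(5n+20)\dim B+10\dim\tau B}{(5n+20)\dim A+10\dim B}.$$
As $n$ grows, $\rho$ tends to $\dim B/\dim A\geqslant1+1/r$. So a large $n$ gives the assertion.

(iii) Clearly $p(d)\leqslant d^2\dim\Lambda$. Let $V$ be the module given by two generic $n\times n$ matrices, over the field $L$ generated by their entries. It is absolutely simple, and the classes $\xi_\partial(V)$ form a space of dimension $2n^2-(n^2-1)=n^2+1$. Each non-zero class has an absolutely indecomposable middle term, so it stays non-zero under the given wild bimodule $T$. Lemma 1.3.1 (i) gives
$$p(nr)\geqslant\rk(T\otimes V)=n^2+1.$$
Hence $c\geqslant1/r^2$, and Proposition 1.3.2 applies.

The final assertion follows from (i), Drozd's theorem and \cite[Theorem D]{CB1}.\eop

\st{Proof of Theorem 4} (i) The algebra $\Lambda$ is defined over a countable algebraically closed subfield $k_0$. Only countably many components contain a module defined over $k_0$.

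Let $M$ be an indecomposable not defined over $k_0$. Choose an algebraically closed field of definition $L\supseteq k_0$ of least transcendence degree over $k_0$. This degree is finite and positive. Choose an algebraically closed $k_1$ with $k_0\subseteq k_1\subset L$ such that $L/k_1$ has transcendence degree one.

By minimality, the $L$-form of $M$ is moving relative to $k_1$. Its component is quasi-serial by Theorem 2.3.1, and by \S1.1 it is unchanged on passing from $L$ to $k$.

(ii) The exceptions in a given dimension form a stable constructible set. If it had infinitely many orbits, Lemma 1.1.1 would give a moving indecomposable over some $\bar K$ with at least three middle terms. This contradicts Theorem 2.3.1.

(iii) The tame case is \cite[Corollary E]{CB1}. In the wild case, Main Theorem 3 (i) and Lemma 1.1.1 give $|k|$ expanding indecomposables. Components are countable, so these modules lie in $|k|$ components, none of which is a homogeneous tube. Now apply (i).\eop

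\end{document}
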